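\documentclass[letterpaper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\A}{\mathcal A}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\HH}{\mathcal H}
\newcommand{\Y}{\mathcal Y}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\one}{\mathbf 1}

\title{Inhomogeneous plasmas in several dimensions, Landau damping without integrability, and scattering theory\thanks{2020 MSC, 35P25; 35Q83; 37J40; 47A40.}}
\author{Claude}
\date{Autonomous unpublished manuscript}

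\begin{document}
\maketitle

\begin{abstract}
We study the Vlasov-Poisson system in two or more space dimensions, linearized at an inhomogeneous steady state that is a decreasing function of the energy. We assume no smallness, no symmetry, and no integrability of the particle orbits. On the torus $\T^d$, $d\ge2$, we prove Landau damping for a residual set of smooth potentials, which includes explicit trigonometric polynomials of arbitrary amplitude: the field of every finite energy solution converges to the field of a stationary solution. For $d=2$ the phase-space density is, in addition, asymptotic to a freely transported one. In $\R^d$, $d\ge3$, we prove local convergence of the field for every potential with a short range force. We work with the selfadjoint Vlasov-Amp\`ere operator and show that its singular spectrum away from zero carries no field. This is done with fast particles alone, by means of traces on KAM tori in the periodic case and of wave operators in the whole space.
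\end{abstract}

\section{Introduction}\label{intro}

Landau damping, the decay of the electric field in a collisionless plasma, was discovered for homogeneous steady states. For inhomogeneous steady states with trapped particles even the linear theory has relied on the integrability of the particle motion, and hence on one space dimension or on symmetry. This paper deals with the linear problem in several dimensions, with no hypothesis on that motion.

Let $X$ be the torus $\T^d=(\R/2\pi\Z)^d$, $d\ge2$, or the space $\R^d$, $d\ge3$. With all physical constants equal to one, electrons moving in a fixed background of charge $n(x)$ obey
\begin{equation}\label{vp}
\partial_tf+v\cdot\nabla_xf-\nabla\Phi\cdot\nabla_vf=0,\qquad -\Delta\Phi=\int_{\R^d}f\,dv-n(x).
\end{equation}
We consider the steady states
\begin{equation}\label{steady}
f_0=h(\E),\qquad \E(x,v):=\tfrac12|v|^2+V(x),\qquad \Phi=V,\qquad h'<0.
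\end{equation}
As in \cite{de1,hm,we}, the potential $V$ is prescribed and the background is $n:=\Delta V+\int f_0\,dv$. For any $V$ that we consider, $n$ is positive once $h$ is multiplied by a large constant. Put $w:=|h'(\E)|$, and write $f=f_0+\varepsilon wg$ and $-\nabla\Phi=-\nabla V+\varepsilon F$. We call $F$ the field. To first order in $\varepsilon$, $F$ is a gradient and
\begin{equation}\label{lin}
\partial_tg+v\cdot\nabla_xg-\nabla V\cdot\nabla_vg=v\cdot F,\qquad \operatorname{div}F=\int_{\R^d}wg\,dv .
\end{equation}
The conserved energy is $\iint w|g|^2\,dx\,dv+\int|F|^2dx$. Each solution of finite energy has a stationary component $(g_\infty,F_\infty)$, its orthogonal projection onto the stationary solutions. The question is whether $F(t)\to F_\infty$. Our answer, Theorem~\ref{main}, covers all solutions of finite energy and reads as follows.
\begin{enumerate}
\item[(I)] On $\T^d$, $d\ge2$, there is a residual set of potentials in $C^\infty(\T^d)$, independent of $h$, for which
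\[
\lim_{t\to\pm\infty}\|F(t)-F_\infty\|_{H^\sigma(\T^d)}=0,\qquad \sigma<1 .
\]
The same holds in spaces of analytic or finitely differentiable potentials. It also holds, for example, for $V=c_1\cos x_1+c_2\cos(x_1+3x_2)+c_3\cos(3x_1+4x_2)$ with any nonzero amplitudes.
\item[(II)] On $\T^2$, for the same potentials, $g(t)-g_\infty$ is asymptotic in the energy norm to a density transported along the solutions of $\ddot x=-\nabla V(x)$.
\item[(III)] In $\R^d$, $d\ge3$, the convergence in (I) holds locally for \emph{every} potential with bounded derivatives up to order two and $|\nabla V|\le C(1+|x|)^{-2-\delta}$, $\delta>0$.
\end{enumerate}
The results are linear and give no rate. In the periodic case we do not decide whether every potential is covered.

Our plan comes from Weder's paper \cite{we} on one-dimensional BGK waves. There the Gauss law is replaced by Amp\`ere's law, so that the evolution is generated by a selfadjoint operator $\A$. This operator is compared with the transport operator through trace maps on the resonant orbits and through wave operators. Damping then follows, for data in the absolutely continuous subspace, from the Gauss law and compactness. The selfadjoint formulation goes back to Despr\'es \cite{de1,de2}; see also \cite{cdrw}.

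For $d\ge2$ there are in general no energy-angle variables, the spectral type of the transport operator is unknown, and no limiting absorption principle is available. We show that none of these is needed. A vector in the singular subspace of $\A$ cannot exchange energy with \emph{any} family of resonant particles, whatever the remaining particles do. It is therefore enough to find one family that detects every field, and we use very fast particles. In $\R^d$ they scatter along almost straight lines. On $\T^d$ many of them lie on KAM tori. To leading order in the inverse speed, the traces on these tori detect the Fourier modes that are not parallel to a mode of $V$. The other modes are detected at the next order, through their coupling with $V$.

The previous results known to us are the following. Homogeneous states are well understood, also nonlinearly; see \cite{mv} and, for recent work in the whole space, \cite{in}. In one dimension, Despr\'es \cite{de1} proved damping for inhomogeneous Boltzmannian states with a small parameter, and in \cite{de2} he obtained completeness of the wave operators by a trace class method. Guo and Lin \cite{gl} constructed stable BGK waves without embedded eigenvalues. Had\v zi\'c and Moreno \cite{hm} excluded embedded eigenvalues for small periods and deduced damping in time average. Weder \cite{we} removed the smallness for data in the absolutely continuous subspace, and located the singular spectrum in a closed null set. Faou, Horsin and Rousset \cite{fhr} obtained rates for the HMF model under a Penrose condition. In three dimensions, \cite{hrss,hs} prove damping for radial perturbations of small gravitating shells around a point mass. All these works on inhomogeneous states concern integrable orbits. To the best of our knowledge, (I)--(III) are the first damping results for steady states with trapped particles that do not require integrability.

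Several ingredients have antecedents. The vanishing of the resonant Fourier coefficients of an eigenfunction is the starting point of the arguments in \cite{hm,hrss}. Testing singular spectrum through the infinite derivative of the spectral measure is familiar from the Aronszajn-Donoghue theory \cite{do}. High velocity limits are the basis of the method of Enss and Weder in inverse scattering \cite{ew}. For KAM tori of fast particles in periodic potentials see \cite{ak}, and for the splitting of a periodic potential along rational lines see \cite{ert}.

Section~\ref{not} fixes the notation, and Section~\ref{va} introduces the operator $\A$. In Section~\ref{sing} we derive the condition that singular spectrum imposes on a periodic field. Section~\ref{tori} evaluates this condition on invariant tori, and Section~\ref{gen} shows that generically it forces the field to vanish. Section~\ref{wave} is devoted to the wave operators, in $\R^d$ and on $\T^2$. The main theorem is in Section~\ref{landau}. Appendix~\ref{app} contains a composition estimate.

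\section{Notations and definitions}\label{not}

Scalar products are linear in the first argument, $\langle x\rangle:=(1+|x|^2)^{1/2}$, and $C,c$ are positive constants that may change from line to line. For a selfadjoint operator $B$, $\one_I(B)$ is the spectral projector of the Borel set $I$, and $\HH_{\rm ac}(B)$ is the absolutely continuous subspace. The singular subspace $\HH_{\rm sing}(B)$ is its orthogonal complement.

On $\T^d$ we write $\varphi=\sum_k\hat\varphi(k)e^{ik\cdot x}$, and we set
\[
\Y:=\{\varphi\in H^{-d}(\T^d):\hat\varphi(0)=0\}.
\]
The norms of $C^m$ and $W^{m,\infty}$ are the largest of the suprema of the operator norms of the derivatives of orders $0,\dots,m$. For a real trigonometric polynomial $V_0$ we denote
\[
\Sigma:=\{j\in\Z^d\setminus\{0\}:\hat V_0(j)\ne0\},\qquad
\Lambda:=\{0\}\cup\bigcup_{j\in\Sigma}(\R j\cap\Z^d).
\]
A set is residual if it contains a countable intersection of dense open sets.

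\section{The steady states and the Vlasov-Amp\`ere operator}\label{va}

The following assumption is in force throughout.

\begin{assumption}\label{ass}
\begin{enumerate}
\item[(a)] $V\in C^2(X)$ is real, and it is bounded together with its first and second derivatives.
\item[(b)] $h\in C^1([\inf V,\infty))$ tends to zero at infinity, and $0<-h'(s)\le C(1+|s|)^{-(d+3)/2}$.
\end{enumerate}
\end{assumption}

Maxwellians and Fermi-Dirac distributions are examples. The weight $w$ is continuous, positive, even in $v$, and $w\le C\langle v\rangle^{-d-3}$.

Let $\HH_1:=L^2(X\times\R^d,w\,dx\,dv)$. Let $\HH_2$ be the closure of $\{\nabla\psi:\psi\in C_0^\infty(X)\}$ in $L^2(X,\mathbb C^d)$, and let $\mathbb P$ be the orthogonal projector onto $\HH_2$. The space of states is $\HH:=\HH_1\oplus\HH_2$. The maps $g\mapsto\rho_g:=\int wg\,dv$ and $g\mapsto j_g:=\int vwg\,dv$ are bounded from $\HH_1$ into $L^2(X)$, by Schwarz's inequality.

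The flow $S_t$ of $\dot x=v$, $\dot v=-\nabla V(x)$ preserves $\E$ and $dx\,dv$. Hence $e^{it\D}g:=g\circ S_t$ is a strongly continuous unitary group on $\HH_1$. Its selfadjoint generator is the transport operator $\D=-i(v\cdot\nabla_x-\nabla V\cdot\nabla_v)$. We define
\begin{equation}\label{defA}
\A_0(g,F):=(\D g,0),\qquad \A(g,F):=(\D g+iv\cdot F,\,-i\mathbb Pj_g),
\end{equation}
both on the domain $D[\D]\oplus\HH_2$. The equation $i\partial_tU=\A U$ for $U=(g,F)$ consists of the first equation in \eqref{lin} and Amp\`ere's law $\partial_tF=-\mathbb Pj_g$. The latter follows from \eqref{lin}, since $\partial_t\rho_g+\operatorname{div}j_g=0$.

\begin{proposition}\label{gauss}
\begin{enumerate}
\item[\rm(a)] $\A$ is selfadjoint.
\item[\rm(b)] The Gauss law $\operatorname{div}F=\rho_g$ is preserved by $e^{-it\A}$.
\item[\rm(c)] Every $U=(g,F)\perp\Ker\A$ satisfies the Gauss law, and $\|F\|_{H^1(X)}\le C\|U\|_{\HH}$.
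\end{enumerate}
\end{proposition}

\begin{proof}
The maps $F\mapsto v\cdot F$ and $g\mapsto\mathbb Pj_g$ are bounded and adjoint to each other. So $\A-\A_0$ is bounded and symmetric, which gives (a). For $\psi\in C_0^\infty(X)$ we have $\D\psi=-iv\cdot\nabla\psi$ and $j_\psi=0$, so that $(\psi,\nabla\psi)\in\Ker\A$. Orthogonality to all these vectors is the Gauss law in the sense of distributions. This proves (b) and the first part of (c). Finally, $\|\nabla F\|_{L^2}=\|\operatorname{div}F\|_{L^2}=\|\rho_g\|_{L^2}$, because $F$ is a gradient.
\end{proof}

Thus the finite energy solutions of \eqref{lin} are the functions $e^{-it\A}U_0$ with $U_0$ satisfying the Gauss law. We put $\HH_{\rm s}:=\HH_{\rm sing}(\A)\ominus\Ker\A$. This subspace reduces $\A$, and
\begin{equation}\label{dec}
\HH=\Ker\A\oplus\HH_{\rm ac}(\A)\oplus\HH_{\rm s}.
\end{equation}

\begin{definition}
The potential $V$ is \emph{damping} if, for every $h$ as in Assumption~\ref{ass}, every vector $(g,F)\in\HH_{\rm s}$ has $F=0$.
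\end{definition}

\section{The singular spectrum and the resonances}\label{sing}

In Sections~\ref{sing}--\ref{gen} we take $X=\T^d$. Let $\D_V$ be the generator of $g\mapsto g\circ S_t$ in the unweighted space $L^2(\T^d\times\R^d)$, and let $I_\varepsilon(\lambda):=[\lambda-\varepsilon,\lambda+\varepsilon]$.

\begin{definition}\label{silent}
Let $\lambda\in\R\setminus\{0\}$. We say that $\varphi\in\Y$ is \emph{silent} at $(V,\lambda)$ if there are $\varepsilon_n\downarrow0$ and $\varphi_n\in H^1(\T^d)\cap\Y$ such that $\varphi_n\to\varphi$ in $\Y$ and
\begin{equation}\label{sil}
\lim_{n\to\infty}\frac1{\varepsilon_n}\big\|\one_{I_{\varepsilon_n}(\lambda)}(\D_V)\,\one_{\{\E\le\E_1\}}\varphi_n\big\|_{L^2}^2=0\qquad\text{for every }\E_1\in\R .
\end{equation}
\end{definition}

This notion does not involve $h$. Multiples of a silent element are silent.

\begin{theorem}\label{crit}
Suppose that, for every $\lambda\neq0$, the only element that is silent at $(V,\lambda)$ is zero. Then $V$ is damping.
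\end{theorem}

\begin{proof}
Let $U\in\HH_{\rm s}$ and let $\mu$ be its spectral measure. Then $\mu$ is singular and $\mu(\{0\})=0$. For $b\in L^2(\mu)$ write the field of $b(\A)U$ as $-\nabla\varphi[b]$, where $\varphi[b]\in H^1$ has mean zero. We have $\|\varphi[b]\|_{H^1}\le C\|b\|_{L^2(\mu)}$. Hence the $k$-th Fourier coefficient of $\varphi[b]$ equals $\int ba_k\,d\mu$, with $\|a_k\|_{L^2(\mu)}\le C$ uniformly in $k\ne0$. Since $\sum_{k\neq0}|k|^{-2d}<\infty$, the function $\lambda\mapsto\varphi_\lambda:=\sum_{k\ne0}a_k(\lambda)e^{ik\cdot x}$ belongs to $L^2(\mu;\Y)$, and
\begin{equation}\label{rep}
\varphi[b]=\int b(\lambda)\varphi_\lambda\,d\mu(\lambda).
\end{equation}
We apply the differentiation theorems for Radon measures \cite[Chapter 2]{ma}, which extend to $\Y$-valued functions because $\Y$ is separable. For $\mu$-almost every $\lambda$, with $I_\varepsilon=I_\varepsilon(\lambda)$, they give
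\begin{equation}\label{leb}
\lim_{\varepsilon\downarrow0}\frac1{\mu(I_\varepsilon)}\int_{I_\varepsilon}\varphi_{\lambda'}\,d\mu(\lambda')=\varphi_\lambda\ \text{ in }\Y,\qquad
\lim_{\varepsilon\downarrow0}\frac{\varepsilon}{\mu(I_\varepsilon)}=0 .
\end{equation}
The second limit is where we use that $\mu$ is singular.

Fix such a $\lambda\ne0$ and put $U_\varepsilon=(g^\varepsilon,-\nabla\varphi^\varepsilon):=\mu(I_\varepsilon)^{-1}\one_{I_\varepsilon}(\A)U$, with $\varphi^\varepsilon$ of mean zero. By \eqref{rep} and \eqref{leb}, $\varphi^\varepsilon\to\varphi_\lambda$ in $\Y$. Moreover,
\[
\|U_\varepsilon\|=\mu(I_\varepsilon)^{-1/2},\qquad\|(\A-\lambda)U_\varepsilon\|\le\varepsilon\,\mu(I_\varepsilon)^{-1/2}.
\]
As $\D$ is closed, $H^1(\T^d)\subset D[\D]$, and the first component of $(\A-\lambda)U_\varepsilon$ is $(\D-\lambda)g^\varepsilon+\D\varphi^\varepsilon$. Applying $\one_{I_\varepsilon}(\D)$ to it we find, for $\varepsilon<|\lambda|$,
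\[
(|\lambda|-\varepsilon)\|\one_{I_\varepsilon}(\D)\varphi^\varepsilon\|_{\HH_1}\le2\varepsilon\,\mu(I_\varepsilon)^{-1/2}.
\]
By \eqref{leb}, $\varepsilon^{-1}\|\one_{I_\varepsilon}(\D)\varphi^\varepsilon\|^2_{\HH_1}\to0$. Multiplication by $\one_{\{\E\le\E_1\}}$ is bounded from $\HH_1$ into $L^2$ and intertwines $\D$ with $\D_V$. Therefore \eqref{sil} holds, and $\varphi_\lambda$ is silent at $(V,\lambda)$. It follows that $\varphi_\lambda=0$ for $\mu$-almost every $\lambda$. By \eqref{rep} with $b=1$, the field of $U$ vanishes.
\end{proof}

\section{The invariant tori and the trace maps}\label{tori}

We fix $\tau:=d+1$ and $r:=5d+10$. We use the following case of the KAM theorem of P\"oschel \cite[Theorem A]{po}.

\begin{theorem}[P\"oschel]\label{kam}
There is an integer $l=l(d)\ge2$ with the following property. Let $B\subset\R^d$ be an open ball, $B'\subset B$ a closed ball, and $\eta>0$. Then there is $\delta_0>0$ such that, whenever $0<\gamma\le\delta_0$ and $P$ is a real function with $\|P\|_{C^l(\T^d\times B)}\le\delta_0\gamma^2$, there is a $C^1$ embedding $K:\T^d\times B'\to\T^d\times B$ that satisfies the following. For every $p\in B'$ with
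\begin{equation}\label{dio}
|j\cdot p|\ge\gamma|j|^{-\tau},\qquad j\in\Z^d\setminus\{0\},
\end{equation}
the map $\theta\mapsto K(\theta,p)-(\theta,p)$ has $C^r$ norm at most $\eta$, and the curves $s\mapsto K(\theta+sp,p)$ are orbits of the Hamiltonian $\frac12|y|^2+P(x,y)$.
\end{theorem}

Fix a real trigonometric polynomial $V_0$, a vector $k\in\Z^d\setminus\Lambda$, and $\lambda\ne0$. Constants may depend on them. No element of $\Sigma$ is parallel to $k$, and $d\ge2$. So there is $e_0\perp k$ with $j\cdot e_0\ne0$ for all $j\in\Sigma$. Take balls $B'\subset B$ as in Theorem~\ref{kam}, centered at $e_0$, such that $j\cdot y\ne0$ for $j\in\Sigma$ and $y\in\overline B$. We define the compact set
\[
\Omega:=\{p\in B':|j\cdot p|\ge\gamma_0|j|^{-\tau}\text{ for all }j\in\Z^d\setminus\R k\}.
\]
For $|t|\le t_0$, with $t_0$ small, the slice $B'\cap\{k\cdot p=t\}$ is a $(d-1)$-dimensional ball of radius bounded below. If $j\in\Z^d\setminus\R k$, the component of $j$ orthogonal to $k$ has length at least $1/|k|$. Hence the condition indexed by $j$ removes from the slice a set of measure at most $C\gamma_0|j|^{-\tau}$. As $\tau>d$, we can fix $\gamma_0>0$ so small that
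\begin{equation}\label{slice}
\operatorname{meas}_{d-1}\big(\Omega\cap\{k\cdot p=t\}\big)\ge c>0,\qquad|t|\le t_0 .
\end{equation}
For a large parameter $R$, which sets the speed of the particles, let
\[
\Omega_R:=\{p\in\Omega:|Rk\cdot p-\lambda|\le|\lambda|/2\}.
\]
If $p\in\Omega_R$ and $j\neq0$ is an integer vector parallel to $k$, then $|j\cdot p|\ge|\lambda|/(2|k|R)$. So, for large $R$, all $p\in\Omega_R$ satisfy \eqref{dio} with $\gamma=|\lambda|/(2|k|R)$.

Let $\mathcal Z$ be the set of all $\xi:\T^d\to\R^d$ with $\|\xi\|_{W^{r,\infty}}\le1/4$. It is compact in $C^{r-1}$.

\begin{proposition}\label{fast}
There is $R_0$ such that, if $R\ge R_0$ and $\|V-V_0\|_{C^l}\le R^{-3}$, there is a $C^1$ embedding $\Psi:\T^d\times B'\to\T^d\times\R^d$ with the following properties. For $p\in\Omega_R$,
\begin{equation}\label{conj}
S_t\Psi(\theta,p)=\Psi(\theta+tRp,p),
\end{equation}
and the $x$-component of $\Psi(\theta,p)$ is $\theta+\xi_p(\theta)$, where $\xi=\xi_p$ belongs to $\mathcal Z$ and solves
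\begin{equation}\label{hull}
(p\cdot\nabla_\theta)^2\xi=-R^{-2}(\nabla V)(\theta+\xi).
\end{equation}
\end{proposition}

\begin{proof}
With $v=Ry$ and the time $s=Rt$, the Hamiltonian is $\frac12|y|^2+R^{-2}V(x)$. The function
\[
G(x,y):=-\sum_{j\in\Sigma}\frac{\hat V_0(j)}{i\,j\cdot y}\,e^{ij\cdot x}
\]
is real and smooth near $\T^d\times\overline B$, and $y\cdot\nabla_xG=\hat V_0(0)-V_0$. For large $R$ the relations
\[
y=y'+R^{-2}\nabla_xG(x,y'),\qquad x'=x+R^{-2}\nabla_yG(x,y')
\]
define a symplectic embedding $(x',y')\mapsto(x,y)$ of $\T^d\times B$. It differs from the identity by $O(R^{-2})$ in every $C^m$ norm. Up to a constant, the Hamiltonian becomes $\frac12|y'|^2+P$, where
\[
P=\tfrac12R^{-4}|\nabla_xG(x,y')|^2+R^{-2}(V-V_0)(x).
\]
Thus $\|P\|_{C^l}\le CR^{-4}$, while $\gamma^2=cR^{-2}$. For large $R$, Theorem~\ref{kam} applies with $\eta=1/8$. We obtain $\Psi$ by composing $K$ with the two changes of variables. Equation \eqref{hull} is Newton's equation along the orbits \eqref{conj}.
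\end{proof}

We define
\begin{equation}\label{Q}
Q(\varphi,\xi):=\frac1{(2\pi)^d}\int_{\T^d}\varphi(\theta+\xi(\theta))\,e^{-ik\cdot\theta}\,d\theta .
\end{equation}
By Lemma~\ref{comp}, this makes sense for $\varphi\in\Y$ and $\|\xi\|_{C^{d+3}}\le1/2$.

\begin{proposition}\label{trace}
Let $R$ and $V$ be as in Proposition~\ref{fast}, with $R_0\geq 2|\lambda|/t_0$. Let $\varphi$ be silent at $(V,\lambda')$, where $|\lambda'-\lambda|<|\lambda|/2$. Then there are $p\in\Omega$ with $Rk\cdot p=\lambda'$ and a solution $\xi\in\mathcal Z$ of \eqref{hull} such that $Q(\varphi,\xi)=0$.
\end{proposition}

\begin{proof}
Consider the trace map
\[
(\mathcal Lu)(p):=\frac1{(2\pi)^d}\int_{\T^d}u(\Psi(\theta,p))\,e^{-ik\cdot\theta}d\theta,\qquad p\in\Omega_R .
\]
It is bounded from $L^2(\T^d\times\R^d)$ into $L^2(\Omega_R)$, because $\Psi$ is injective and its Jacobian is bounded below. By \eqref{conj}, $\mathcal Le^{it\D_V}=e^{itRk\cdot p}\mathcal L$. Hence $\mathcal L\one_I(\D_V)=\one_I(Rk\cdot p)\mathcal L$ for every interval $I$.

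Take $\varphi_n,\varepsilon_n$ as in Definition~\ref{silent}, and take $\E_1$ above the maximum of $\E$ on the range of $\Psi$. Then \eqref{sil} gives
\[
\int_{O_n}|Q(\varphi_n,\xi_p)|^2dp=o(\varepsilon_n),\qquad O_n:=\{p\in\Omega_R:|Rk\cdot p-\lambda'|\le\varepsilon_n\}.
\]
By \eqref{slice}, $O_n$ has measure at least $c\varepsilon_n/R$ for large $n$. So there are $p_n\in O_n$ with $Q(\varphi_n,\xi_{p_n})\to0$. Along a subsequence, $p_n\to p$ and $\xi_{p_n}\to\xi\in\mathcal Z$ in $C^{r-1}$. Equation \eqref{hull} passes to the limit, and $Q(\varphi,\xi)=0$ by Lemma~\ref{comp}(a).
\end{proof}

We now let the speed tend to infinity. For use in Section~\ref{gen} we allow the potential to vary.

\begin{theorem}\label{rel}
Let $V_0$ be a real trigonometric polynomial. Suppose that $V_n\to V_0$ in $C^l$, that $\lambda_n\to\lambda\ne0$, that $\varphi_n$ is silent at $(V_n,\lambda_n)$, and that $\varphi_n\to\varphi$ weakly in $\Y$. Then, for every $k\in\Z^d\setminus\Lambda$:
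\begin{enumerate}
\item[\rm(a)] $\hat\varphi(k)=0$.
\item[\rm(b)] There is $e\perp k$, with $j\cdot e\ne0$ for all $j\in\Sigma$, such that
\begin{equation}\label{second}
\sum_{j\in\Sigma}\frac{(k-j)\cdot j}{(j\cdot e)^2}\,\hat\varphi(k-j)\,\hat V_0(j)=0 .
\end{equation}
\end{enumerate}
\end{theorem}

\begin{proof}
Fix $k\notin\Lambda$ and $R\ge R_0$. Proposition~\ref{trace} applies to $(V_n,\lambda_n,\varphi_n)$ for large $n$. Letting $n\to\infty$ along a subsequence and using Lemma~\ref{comp}(a), we obtain $p_R\in\Omega$ and $\xi_R\in\mathcal Z$ with
\begin{equation}\label{limR}
Rk\cdot p_R=\lambda,\qquad(p_R\cdot\nabla)^2\xi_R=-R^{-2}(\nabla V_0)(\theta+\xi_R),\qquad Q(\varphi,\xi_R)=0 .
\end{equation}
Replacing $\xi_R(\theta)$ by $\xi_R(\theta-a)-a$, where $a$ is the mean of $\xi_R$, preserves \eqref{limR}. So we may assume that $\xi_R$ has mean zero and $\|\xi_R\|_{W^{r,\infty}}\le1/2$.

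We claim that, with $m:=r-2\tau=3d+8$ and $C$ independent of $R$,
\begin{equation}\label{small}
\|\xi_R\|_{H^m}\le CR^{-2}.
\end{equation}
Let $\Pi$ be the projector onto the Fourier modes in $\R k$. The function $(\nabla V_0)(\theta+\xi_R)$ is bounded in $H^r$, and $p_R\in\Omega$. Therefore \eqref{limR} gives $\|(1-\Pi)\xi_R\|_{H^m}\le CR^{-2}$. Next, for $j\in\Sigma$ the modes of $e^{ij\cdot\theta}e^{ij\cdot\Pi\xi_R}$ lie in $j+\R k$, which does not meet $\R k$. Hence $\Pi[(\nabla V_0)(\theta+\Pi\xi_R)]=0$. The nonzero modes $j\in\R k$ satisfy $|j\cdot p_R|\ge|\lambda|/(|k|R)$. Using \eqref{limR} again, and that $H^m$ is an algebra, we get
\[
\|\Pi\xi_R\|_{H^m}\le C\|(\nabla V_0)(\theta+\xi_R)-(\nabla V_0)(\theta+\Pi\xi_R)\|_{H^m}\le C\|(1-\Pi)\xi_R\|_{H^m}.
\]
This proves \eqref{small}.

The embedding $H^m\subset C^{d+3}$ is compact. So, along a sequence $R\to\infty$, $\zeta_R:=R^2\xi_R\to\zeta$ in $C^{d+3}$ and $p_R\to e\in\Omega$. By \eqref{limR}, $e\perp k$ and $(e\cdot\nabla)^2\zeta=-\nabla V_0$. Since $e\in\Omega$, we have $j\cdot e\neq0$ and
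\begin{equation}\label{zeta}
\hat\zeta(j)=\frac{ij\,\hat V_0(j)}{(j\cdot e)^2},\qquad j\in\Z^d\setminus\R k .
\end{equation}
By Lemma~\ref{comp}(b) and \eqref{limR},
\begin{equation}\label{expand}
0=\hat\varphi(k)+R^{-2}\sum_{j\in\Z^d}i\hat\varphi(k-j)\,(k-j)\cdot\hat\zeta_R(j)+O(R^{-4}).
\end{equation}
Letting $R\to\infty$ we get $\hat\varphi(k)=0$. Since $k\notin\Lambda$ was arbitrary, (a) is proved. Now multiply \eqref{expand} by $R^2$ and let $R\to\infty$. This gives $\sum_j\hat\varphi(k-j)(k-j)\cdot\hat\zeta(j)=0$. If $j\in\R k$, then $k-j$ is zero or lies outside $\Lambda$, so that term vanishes by (a). The other terms give \eqref{second}, by \eqref{zeta}.
\end{proof}

\section{The generic periodic potentials}\label{gen}

We call a pair $(q,J)\in(\Z^d\setminus\{0\})\times\Sigma$ \emph{isolated} if $q\cdot J\ne0$ and
\begin{equation}\label{iso}
q+J-j\notin\Lambda\qquad\text{for all }j\in(\Sigma\cup\{0\})\setminus\{q,J\}.
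\end{equation}

\begin{lemma}\label{triangle}
Let $V_0$ and $\varphi$ be as in Theorem~\ref{rel}. If the pairs $(q,J_1)$, $(q,J_2)$ and $(J_1,J_2)$ are isolated, then $\hat\varphi(q)=0$.
\end{lemma}

\begin{proof}
Let $(q,J)$ be isolated. Then $k:=q+J\notin\Lambda$, and in particular $q\ne J$. By \eqref{iso} and Theorem~\ref{rel}(a), the only terms that can survive in \eqref{second} are $j=J$ and, if $q\in\Sigma$, $j=q$. Both have the coefficient $(q\cdot J)/(J\cdot e)^2\ne0$, because $q\cdot e=-J\cdot e$. Hence
\[
\hat\varphi(q)\hat V_0(J)+\hat\varphi(J)\hat V_0(q)=0 .
\]
Put $a_i:=\hat\varphi(J_i)/\hat V_0(J_i)$. The three pairs give $\hat\varphi(q)=-a_1\hat V_0(q)$, $\hat\varphi(q)=-a_2\hat V_0(q)$, and $a_1+a_2=0$. Adding the first two equations we get $\hat\varphi(q)=0$.
\end{proof}

Let $\mathscr X$ be a real Fr\'echet space that is continuously embedded in $C^l(\T^d)$ and contains the real trigonometric polynomials as a dense subspace. Examples are $C^\infty$, $C^m$ with $m\ge l$, and the space of analytic functions with norm $\sum_j|\hat V(j)|e^{a|j|}$, $a>0$.

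\begin{theorem}\label{generic}
The damping potentials form a residual subset of $\mathscr X$.
\end{theorem}

\begin{proof}
For $N\in\mathbb N$ let $Z_N:=\{q\in\Z^d:0<|q|\le N\}$. Let $\mathscr S_N$ be the set of $V\in\mathscr X$ for which some $\varphi$ is silent at some $(V,\lambda)$, with
\[
N^{-1}\le|\lambda|\le N,\qquad\|\varphi\|_{\Y}\le1,\qquad\max_{q\in Z_N}|\hat\varphi(q)|\ge N^{-1}.
\]
These sets increase with $N$. By Theorem~\ref{crit}, a potential that is not damping belongs to one of them. So it suffices to prove that each $\mathscr S_N$ is nowhere dense. For this we approximate an arbitrary real trigonometric polynomial $V_*$ by potentials outside the closure of $\mathscr S_N$. Increasing $N$, we may assume that the nonzero modes of $V_*$ lie in $Z_N$.

We choose $J_1,J_2\in\Z^d$ such that:
\begin{enumerate}
\item[(i)] $J_1$ and $J_2$ are neither parallel nor orthogonal to each other, or to any element of $Z_N$.
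\item[(ii)] If $m_1,m_2\in\Z$ and $q'\in\Z^d$ satisfy $|m_i|\le2$ and $|q'|\le2N$, and at least two of $m_1,m_2,q'$ are nonzero, then $m_1J_1+m_2J_2+q'$ is linearly independent of each vector of $Z_N\cup\{J_1,J_2\}$.
\end{enumerate}
Each of these finitely many conditions says that a scalar product or a wedge product does not vanish. As $d\ge2$, each of these products is a polynomial in $(J_1,J_2)$ that is not identically zero. For instance, the wedge product of the vector in (ii) with $J_1$ is $(m_2J_2+q')\wedge J_1$, and $(m_2,q')\ne0$. The zero sets of finitely many nonzero polynomials do not cover $\Z^{2d}$, so the choice is possible.

For $\kappa>0$ put $V_0:=V_*+\kappa(\cos J_1\cdot x+\cos J_2\cdot x)$. Then $\Sigma\subset Z_N\cup\{\pm J_1,\pm J_2\}$. Let $q\in Z_N$ and $\{i,i'\}=\{1,2\}$. The vectors that occur in \eqref{iso} for the pair $(q,J_i)$ are of the form
\[
J_i+q-j\quad(j\in Z_N\cup\{0\},\ j\ne q),\qquad 2J_i+q,\qquad J_i\pm J_{i'}+q .
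\]
For the pair $(J_1,J_2)$ they are of the form
\[
J_1+J_2-j\quad(j\in Z_N\cup\{0\}),\qquad2J_1+J_2,\qquad J_1+2J_2 .
\]
By (ii) none of them is in $\Lambda$. Together with (i), this shows that all these pairs are isolated.

Suppose that $V_n\in\mathscr S_N$ and $V_n\to V_0$ in $\mathscr X$, and let $\lambda_n,\varphi_n$ be as in the definition of $\mathscr S_N$. Along a subsequence, $\lambda_n\to\lambda\ne0$ and $\varphi_n\to\varphi$ weakly, with $\max_{Z_N}|\hat\varphi|\ge N^{-1}$. But $\hat\varphi=0$ on $Z_N$ by Lemma~\ref{triangle}, a contradiction. Hence $V_0$ is not in the closure of $\mathscr S_N$. Finally, $V_0\to V_*$ in $\mathscr X$ as $\kappa\to0$.
\end{proof}

\begin{proposition}\label{ex}
Let $V=\sum_{a=1}^3c_a\cos(j_a\cdot x+\alpha_a)$, with real $\alpha_a$ and real $c_a\ne0$. Then $V$ is damping in each of the following cases.
\begin{enumerate}
\item[\rm(a)] $d\ge3$, and $j_1,j_2,j_3\in\Z^d$ are linearly independent and pairwise nonorthogonal.
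\item[\rm(b)] $d\ge2$, and $j_1=(1,0)$, $j_2=(1,3)$, $j_3=(3,4)$, completed by zeros.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\varphi$ be silent at $(V,\lambda)$, and use Theorem~\ref{rel} with $V_0=V$ and constant sequences. By Lemma~\ref{triangle} and Theorem~\ref{crit}, it is enough to show that $(q,j_b)$ is isolated whenever $q=\nu j_a$ is a nonzero integer vector and $\{a,b,c\}=\{1,2,3\}$. In both cases $q\cdot j_b\ne0$. The vectors in \eqref{iso} are
\[
\nu'j_a+mj_b\quad(\nu'\ne0,\ m\in\{1,2\}),\qquad \nu j_a+j_b\pm j_c .
\]
In case (a) none of them is in $\Lambda$. In case (b) the $j_a$ are primitive, so $\nu$ and $\nu'$ are integers. The three determinants $|\det(j_a,j_b)|$ are $3$, $4$ and $5$. If one of the listed vectors were a multiple of $j_1$, $j_2$ or $j_3$, taking the determinant with that vector would show that one of the numbers $3,4,5$ divides twice another one. This is false.
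\end{proof}

\section{The wave operators}\label{wave}

\subsection{The whole space}

\begin{theorem}\label{whole}
Let $X=\R^d$, $d\ge3$, and suppose that $|\nabla V(x)|\le C\langle x\rangle^{-2-\delta}$ for some $\delta>0$. Then $V$ is damping.
\end{theorem}

\begin{proof}
Let $U\in\HH_{\rm s}$, and let $F(t)$ be the field of $e^{-it\A}U$. By density we may assume that $U=\one_I(\A)U$ for a bounded interval $I$. Then $F(t)$, $F'(t)$ and $F''(t)$ are bounded in $L^2$.

\emph{Step 1: the fast orbits.} Let $a(x,y):=\beta(y)\Delta^2\alpha(x)$. Here $\alpha\in C_0^\infty(\R^d)$, and $\beta\ge0$ is smooth, radial, nonzero, and supported in $1<|y|<2$. As before put $v=Ry$ and $s=Rt$. Let $a_R(s,x,y)$ be the result of transporting $a$ for a time $s$ by the flow of $\frac12|y|^2+R^{-2}V(x)$, and let $a_\infty(s,x,y):=a(x-sy,y)$. In terms of $z:=x-sy$ the equations of motion are
\[
\frac{dz}{ds}=sR^{-2}\nabla V(z+sy),\qquad\frac{dy}{ds}=-R^{-2}\nabla V(z+sy).
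\]
As long as $(z,y)$ is within distance $1/2$ of $\operatorname{supp}a$, we have $|z+sy|\ge|s|/2-C$, and the right-hand sides are at most $CR^{-2}\langle s\rangle^{-1-\delta}$. By a continuity argument, for large $R$, a solution $(z(s),y(s))$ that meets $\operatorname{supp}a$ at some time stays within $CR^{-2}$ of that point for all times. Along a solution, $a_R=a(z(0),y(0))$ and $a_\infty=a(z(s),y(s))$. Consequently $|a_R-a_\infty|\le CR^{-2}$, and both functions are supported in
\begin{equation}\label{supp}
\{|x-sy|\le C,\ 1/2\le|y|\le3\}.
\end{equation}
For fixed $s$ and $x$ this set of $y$ has measure at most $C\langle s\rangle^{-d}$, and it is empty unless $|x|\le C\langle s\rangle$. Hence the currents $M_R(s,x):=\int y\,a_R\,dy$, $R\le\infty$, satisfy
\begin{equation}\label{cur}
\|M_R(s)\|_{L^2}\le C\langle s\rangle^{-d/2},\qquad\|M_R(s)-M_\infty(s)\|_{L^2}\le CR^{-2}\langle s\rangle^{-d/2}.
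\end{equation}

\emph{Step 2: the wave operators.} Put $u(x,v):=a(x,v/R)/w(x,v)$. Since $w$ is invariant under $S_t$, we have $u\in D[\D]$ and $e^{-it\D}u=a_R(Rt,x,v/R)/w$. By \eqref{defA},
\[
\frac d{dt}\,e^{it\A}e^{-it\A_0}(u,0)=R^{d+1}e^{it\A}\big(0,\mathbb PM_R(Rt)\big).
\]
This is integrable in $t$, by \eqref{cur} and since $d\ge3$. So the limits $W_\pm(u,0):=\lim_{t\to\pm\infty}e^{it\A}e^{-it\A_0}(u,0)$ exist. By the intertwining relations, the spectral measure of $W_\pm(u,0)$ for $\A$ equals that of $u$ for $\D$. Its Fourier transform $(e^{-it\D}u,u)_{\HH_1}$ has compact support by \eqref{supp}. Hence $W_\pm(u,0)\in\HH_{\rm ac}(\A)$, and $U$ is orthogonal to $W_+(u,0)-W_-(u,0)$. This means that
\[
\int_\R\big(F(s/R),M_R(s)\big)_{L^2}\,ds=0 .
\]
By \eqref{cur} it follows that
\begin{equation}\label{almost}
\int_\R\big(F(s/R),M_\infty(s)\big)_{L^2}\,ds=O(R^{-2}).
\end{equation}

\emph{Step 3: the limit $R\to\infty$.} We have $\int\beta(y)e^{-ik\cdot y}dy=b(|k|)$, where $b$ is an even Schwartz function on $\R$ and $b_0:=\int_\R b=2\pi\int_{\{y_1=0\}}\beta>0$. The Fourier transform of $M_\infty$ in $x$ is
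\[
\hat M_\infty(s,k)=ik|k|^3\,b'(s|k|)\,\hat\alpha(k).
\]
In particular $\|M_\infty(s)\|_{L^2}\le C\langle s\rangle^{-4}$. We insert $F(s/R)=F(0)+(s/R)F'(0)+O(s^2/R^2)$ in \eqref{almost}. The coefficients of $R^0$ and $R^{-1}$ must vanish, and the second of them is $(F'(0),\int sM_\infty(s)\,ds)_{L^2}$. Moreover,
\[
\int_\R s\,\hat M_\infty(s,k)\,ds=-ib_0\,k|k|\,\hat\alpha(k).
\]
As $\alpha$ is arbitrary, $\operatorname{div}F'(0)=0$. Since $F'(0)\in\HH_2$, we get $F'(0)=0$.

The same argument applies to each $e^{-it\A}U$, so $F(t)$ is constant. Since $U\perp\Ker\A$, the time averages of $e^{-it\A}U$ tend to zero. Therefore $F=0$.
\end{proof}

\subsection{The two-dimensional torus}

We use Pearson's theorem in the following form \cite[Theorem 6.2.3]{ya}. Let $B_0$ and $B$ be selfadjoint in two Hilbert spaces, and let $\mathcal J$ be a bounded operator from the first into the second that maps $D[B_0]$ into $D[B]$. If $B\mathcal J-\mathcal JB_0$ extends to a trace class operator, then $e^{itB}\mathcal Je^{-itB_0}U$ converges as $t\to\pm\infty$ for every $U\in\HH_{\rm ac}(B_0)$.

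\begin{theorem}\label{two}
Let $X=\T^2$, let $V$ be any potential as in Assumption~\ref{ass}, and let $(g(t),F(t))=e^{-it\A}U$ with $U\in\HH_{\rm ac}(\A)$. Then the limits $\lim_{t\to\pm\infty}e^{it\D}g(t)$ exist in $\HH_1$.
\end{theorem}

\begin{proof}
Let $e_k:=(2\pi)^{-1}e^{ik\cdot x}$, $k\ne0$. We first prove that
\begin{equation}\label{avg}
\|(\D+i)^{-1}e_k\|_{\HH_1}\le C|k|^{-1/4}.
\end{equation}
For $a\ge1$ a direct computation gives
\[
e_k=(\D+ia)\frac{e_k}{k\cdot v+ia}+\frac{i\,(k\cdot\nabla V)\,e_k}{(k\cdot v+ia)^2}.
\]
We have $\|(\D+i)^{-1}(\D+ia)\|\le a$. Since $w\le C\langle v\rangle^{-5}$, we also have $\|(k\cdot v+ia)^{-n}\|^2_{\HH_1}\le C|k|^{-1}a^{1-2n}$ for $n=1,2$. So the left-hand side of \eqref{avg} is at most $C(a^{1/2}|k|^{-1/2}+|k|^{1/2}a^{-3/2})$. We take $a=|k|^{1/2}$.

Let $\mathcal J_0(g,F):=g$, $P:=\one_{[-L,L]\setminus\{0\}}(\A)$, and $P_N:=\one_{[-N,N]}(\D)$. By density we may assume that $U=PU$ for some $L$. By \eqref{defA}, $\D\mathcal J_0P$ is bounded. For $(g,F)$ in the range of $P$, the Gauss law gives $F=-\nabla\varphi$ with $\varphi=\sum_{k\ne0}|k|^{-2}(g,e_k)_{\HH_1}e_k$. Hence $\mathcal J:=P_N\mathcal J_0P$ satisfies
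\[
\D\mathcal J-\mathcal J\A=-\sum_{k\ne0}|k|^{-2}\,(\mathcal J_0P\,\cdot\,,e_k)_{\HH_1}\,P_N\D e_k .
\]
The norm of the functional $(\mathcal J_0P\,\cdot\,,e_k)_{\HH_1}$ and the norm of $P_N\D e_k$ are both at most $C\|(\D+i)^{-1}e_k\|$, with $C$ depending on $L$ and $N$. By \eqref{avg} the trace norm is at most $C\sum|k|^{-5/2}$, which is finite in two dimensions. By Pearson's theorem, $e^{it\D}P_Ng(t)$ converges as $t\to\pm\infty$. Finally, $\|(1-P_N)g(t)\|\le N^{-1}\|\D\mathcal J_0P\|\,\|U\|$ for all $t$, and we let $N\to\infty$.
\end{proof}

\section{Large time asymptotics and Landau damping}\label{landau}

For $U_0\in\HH$ we write $(g(t),F(t)):=e^{-it\A}U_0$, and we denote by $(g_\infty,F_\infty)$ the orthogonal projection of $U_0$ onto $\Ker\A$. If $U_0$ satisfies the Gauss law, then by Proposition~\ref{gauss} $(g(t),F(t))$ solves \eqref{lin}, and $(g_\infty,F_\infty)$ is a stationary solution of \eqref{lin}.

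\begin{theorem}\label{main}
Suppose that Assumption~\ref{ass} holds, and let $0\le\sigma<1$.
\begin{enumerate}
\item[\rm(a)] Let $X=\T^d$, $d\ge2$. Let $V$ belong to the residual subset of $\mathscr X$ given by Theorem~\ref{generic}, or be as in Proposition~\ref{ex}. Then, for every $U_0\in\HH$,
\[
\lim_{t\to\pm\infty}\|F(t)-F_\infty\|_{H^\sigma(\T^d)}=0 .
\]
\item[\rm(b)] If moreover $d=2$, there are $g^{(\pm)}\in\HH_1$ such that
\[
\lim_{t\to\pm\infty}\|g(t)-g_\infty-g^{(\pm)}\circ S_{-t}\|_{\HH_1}=0 .
\]
\item[\rm(c)] Let $X=\R^d$, $d\ge3$, and $|\nabla V|\le C\langle x\rangle^{-2-\delta}$ with $\delta>0$. Then, for every $U_0\in\HH$ and every ball $B$,
\[
\lim_{t\to\pm\infty}\|F(t)-F_\infty\|_{H^\sigma(B)}=0 .
\]
\end{enumerate}
\end{theorem}

\begin{proof}
In all cases $V$ is damping, by Theorem~\ref{generic}, Proposition~\ref{ex}, or Theorem~\ref{whole}. Decompose $U_0=(g_\infty,F_\infty)+U_{\rm ac}+U_{\rm s}$ according to \eqref{dec}. The field of $e^{-it\A}U_{\rm s}$ is zero for all $t$. So $F(t)-F_\infty$ is the field of $e^{-it\A}U_{\rm ac}$. It tends weakly to zero in $L^2$ by the Riemann-Lebesgue lemma, and it is bounded in $H^1$ by Proposition~\ref{gauss}(c). Rellich's theorem gives (a) and (c).

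Since its field vanishes, $e^{-it\A}U_{\rm s}=e^{-it\A_0}U_{\rm s}$, so this part is transported exactly. Applying Theorem~\ref{two} to $U_{\rm ac}$ we obtain (b).
\end{proof}

\begin{remark}
On the torus, $(g_\infty,F_\infty)=0$ if $U_0$ satisfies the Gauss law and $g(0)\perp\Ker\D$. Indeed, by \eqref{defA} every element of $\Ker\A$ has the form $(g',0)+(\psi,\nabla\psi)$, with $g'\in\Ker\D$ and $\psi\in H^1$.
\end{remark}

\begin{remark}
The damping need not be inherited from phase mixing of the trapped particles. In (c), $V$ may equal $\frac12|x|^2$ in a ball. Then $\D$ has eigenfunctions of the form $b(\E)(x_1+iv_1)$, localized in that ball, whose densities oscillate forever under free transport. The self-consistent field converges nevertheless.
\end{remark}

\appendix
\section{Appendix}\label{app}

\begin{lemma}\label{comp}
Let $k\in\Z^d$ and $\|\xi\|_{C^{d+3}}\le1/2$. The functional $Q(\cdot,\xi)$ in \eqref{Q} extends continuously to $H^{-d}(\T^d)$, and the following holds.
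\begin{enumerate}
\item[\rm(a)] If $\varphi_n\to\varphi$ weakly in $H^{-d}$ and $\xi_n\to\xi$ in $C^{d+3}$, with $\|\xi_n\|_{C^{d+3}}\le1/2$, then $Q(\varphi_n,\xi_n)\to Q(\varphi,\xi)$.
\item[\rm(b)] With $C$ depending only on $d$ and $k$,
\[
\Big|Q(\varphi,\xi)-\hat\varphi(k)-\sum_{j\in\Z^d}i\hat\varphi(k-j)\,(k-j)\cdot\hat\xi(j)\Big|\le C\|\varphi\|_{H^{-d}}\|\xi\|_{C^{d+3}}^2 .
\]
The sum is at most $C\|\varphi\|_{H^{-d}}\|\xi\|_{C^{d+3}}$ in absolute value.
\end{enumerate}
\end{lemma}

\begin{proof}
For $0\le s\le1$ the map $\mathrm{id}+s\xi$ is a diffeomorphism of $\T^d$, and
\begin{equation}\label{push}
\int\psi(\theta+s\xi(\theta))\,b(\theta)\,d\theta=\int\psi(x)\,b_s(x)\,dx,\qquad b_s:=\frac{b}{\det(I+s\nabla\xi)}\circ(\mathrm{id}+s\xi)^{-1}.
\end{equation}
By the chain rule, $\|b_s\|_{C^{d+2}}\le C\|b\|_{C^{d+2}}$. For $b=e^{-ik\cdot\theta}$, the function $b_1\in C^{d+1}$ depends continuously on $\xi\in C^{d+3}$. This gives the extension and (a).

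It is enough to prove (b) for smooth $\varphi$. By Taylor's formula, the expression inside the absolute value equals
\[
\frac1{(2\pi)^d}\sum_{m,n=1}^d\int_0^1(1-s)\int_{\T^d}(\partial_m\partial_n\varphi)(\theta+s\xi)\,\xi_m\xi_n\,e^{-ik\cdot\theta}\,d\theta\,ds .
\]
We apply \eqref{push} with $\psi=\partial_m\partial_n\varphi$ and $b=\xi_m\xi_ne^{-ik\cdot\theta}$, and use $\|\psi\|_{H^{-d-2}}\le C\|\varphi\|_{H^{-d}}$. The last assertion holds because the sum is the $k$-th Fourier coefficient of $\xi\cdot\nabla\varphi$.
\end{proof}

\end{document}
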